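\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\ce}{{\mathcal E}}
\newcommand{\ck}{{\mathcal K}}
\newcommand{\cn}{{\mathcal N}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cst}{\mathrm{const}}

\begin{document}

\title[Strong approximation of the height process]
{The Koml\'os--Major--Tusn\'ady theorem for the height process of
Galton--Watson trees}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider a critical aperiodic Galton--Watson tree with an exponential
moment, conditioned to have $n$ vertices. We couple its height process
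with a Brownian excursion of duration $n$, without any time change, so
that their uniform distance is $O(\log n)$ with exponential tails. This
order is optimal. We deduce a rate of convergence to the height process
of the super-critical quadratic continuous state branching process.
\end{abstract}

\maketitle

\section{Introduction}

The height process of a plane tree lists the generations of its vertices
in depth-first order. We shall study it for a Galton--Watson tree whose
offspring variable $\xi$, with law $(p_k,k\geq0)$, satisfies
\begin{equation}\label{eq:hyp}
\E[\xi]=1,\quad \sigma^2=\operatorname{Var}(\xi)>0,\quad
\E[e^{c\xi}]<\infty\ \text{ for some }c>0,\quad \gcd\{k;\,p_k>0\}=1.
\end{equation}
Let $T_n$ be this tree conditioned to have $n$ vertices. Let
$v_0,\dots,v_{n-1}$ be its vertices in depth-first order and $H_k$ the
generation of $v_k$, and put $H_n=0$. By Aldous' theorem \cite{A}, see
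also \cite{LG,MM}, the process $\sigma H_{\lfloor nt\rfloor}/(2\sqrt n)$
converges in law to the normalized Brownian excursion $\mathbf e$. Forests
and general branching mechanisms are treated in \cite{DLG}. A
super-critical tree has to be cut at some level. Delmas \cite{D} defined
the corresponding height process in the quadratic case by means of
Brownian motions with drift reflected in $[0,a]$. The convergence of the
cut trees, anticipated in \cite{D}, was proved in \cite{HL} using the
change of measure of \cite{AD}.

These results do not say how close a large tree is to its limit. For
random walks the final answer to this question is the theorem of Koml\'os,
Major and Tusn\'ady \cite{KMT}, which couples the first $n$ steps with a
Brownian motion up to an error $O(\log n)$. The height process is not a
random walk, and in general it is not Markov. One usually compares it with
the \L ukasiewicz walk $S$ of the tree, and Marckert and Mokkadem
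\cite{MM} proved that $H$ and $2S/\sigma^2$ differ by at most
$n^{1/4+\varepsilon}$. This route cannot go below $n^{1/4}$, because the
difference is a sum of about $\sqrt n$ centered terms along an ancestral
line. We know of no published coupling which does better for a general
offspring distribution.

We show that the height process nevertheless satisfies the same inequality
as a random walk. There is a coupling such that for all $x\geq0$
\begin{equation}\label{eq:main}
\P\Big(\max_{0\leq k\leq n}\Big|H_k-\frac{2\sqrt n}{\sigma}\,
\mathbf e(k/n)\Big|>C\log n+x\Big)\leq Ce^{-cx},
\end{equation}
and no coupling has an error $o(\log n)$, see Theorem \ref{th:main}. In
particular Aldous' theorem holds at rate $\log n/\sqrt n$. As an
application, a near-critical tree of either sign, cut at generation $an$,
is within $(\log n)^2/n$ of an excursion of the process of \cite{D}, see
Theorem \ref{th:super}.

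From \cite{KMT} we take the idea of a dyadic scheme with quantile
couplings. We reveal the vertices visited at dyadic times, together with
their ancestors. This cuts the tree into pieces, which we call faces.
Unlike the pieces of a random walk, the faces are not independent, since
the two sides of an ancestral line are correlated. Three facts make the
scheme work. First, once this correlation is averaged out, the midpoint of
a typical face is within $O(1)$ of its Brownian counterpart. Second, the
revealed data can be interpolated by a Brownian path which depends on them
in a Lipschitz way, so that errors add up and are never amplified. Revealed
degrees are built into this interpolation, so that each of them is paid for
only once. Third, the faces which affect a given time, at all scales
together, form a subtree of the dyadic tree with only $O(\log n)$ elements.

Section \ref{sec:B} defines the Brownian interpolation. Section
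\ref{sec:T} describes the faces of the tree and gives a priori estimates.
Section \ref{sec:Q} contains two coupling lemmas, which are used in Section
\ref{sec:S} to split one face. We prove \eqref{eq:main} in Section
\ref{sec:M} and treat the super-critical case in Section \ref{sec:super}.

We set $\mu=\sigma^2/2$ and $\kappa=4/\sigma^2$. Unless otherwise stated,
the positive constants $c$, $C$ and those implied by $O(\cdot)$ depend only
on $p$. They may change from line to line.

\section{Brownian faces}\label{sec:B}

In this section Brownian motions have variance $\kappa$ per unit time. A
\emph{profile} of length $\lambda\geq0$ is a $1$-Lipschitz function
$g:[0,\lambda]\to\R$. The distance between two profiles is
\[
\Delta(g,g')=|\lambda-\lambda'|+\sup_{r\geq0}
|g(r\wedge\lambda)-g'(r\wedge\lambda')|.
\]
Let $\mathbf b$ be a three-dimensional Brownian bridge from $0$ to $0$ with
duration $M$. We set $\rho_t=|\mathbf b_t+(\lambda(1-t/M),0,0)|$ and
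$\underline\rho_t=\min_{[0,t]}\rho$. The \emph{Brownian face} with profile
$g$ and duration $M$ is the process
\[
X^g_t=\rho_t-\underline\rho_t+g(\lambda-\underline\rho_t),\qquad t\in[0,M].
\]
It goes from $g(0)$ to $g(\lambda)$. For $\lambda=0$ and $g=0$ it is the
Brownian excursion of duration $M$. Since $\rho$ and $\underline\rho$ are
$1$-Lipschitz in $\lambda$, two faces built from the same bridge satisfy
\begin{equation}\label{eq:lip}
\|X^g-X^{g'}\|_\infty\leq4\Delta(g,g').
\end{equation}

For $y\in[0,\lambda]$ and $u\geq0$ we define two new profiles. The profile
$g_1^{y,u}$ follows $g$ on $[0,y]$ and then rises with slope $1$ for a
length $u$. The profile $g_2^{y,u}$ descends from $g(y)+u$ to $g(y)$ with
slope $-1$ and then follows $g$ on $[y,\lambda]$. Both are Lipschitz in
$(y,u)$ for $\Delta$. For $N>0$ we set
\begin{equation}\label{eq:h}
\begin{aligned}
h(y,u)&=(y+u)(\lambda-y+u)\,G(y,u),\\
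G(y,u)&=\exp\Big(-\frac{(y-\lambda/2)^2+(u+\lambda/2)^2}{\kappa N}\Big).
\end{aligned}
\end{equation}

\begin{lem}\label{lem:split}
Let $(Y,U)$ have density proportional to $h$ on $[0,\lambda]\times\R_+$.
Given $(Y,U)$, concatenate two independent Brownian faces of duration $N$
with profiles $g_1^{Y,U}$ and $g_2^{Y,U}$. The result is a Brownian face of
duration $2N$ with profile $g$.
\end{lem}

\begin{proof}
The Bessel bridge $\rho$ is a Brownian motion started at $\lambda$ and
conditioned to first hit $0$ at time $2N$. Let $f_t(\ell)$, which is
proportional to $\ell t^{-3/2}e^{-\ell^2/(2\kappa t)}$, be the density of
the first passage time at depth $\ell$. Put $Y=\lambda-\underline\rho_N$
and $U=\rho_N-\underline\rho_N$. By the reflection principle and the Markov
property, $(Y,U)$ has density proportional to $f_N(y+u)f_N(\lambda-y+u)$,
that is to $h$. Given $(Y,U)$ the two halves of $\rho$ are independent. The
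second one is a first passage path of depth $\lambda-Y+U$, and it produces
the face with profile $g_2^{Y,U}$.

Split the first half at its minimum. We get a first passage path of depth
$Y$, followed by a time-reversed first passage path of depth $U$. The
splitting time has density proportional to $f_t(Y)f_{N-t}(U)$, as when a
first passage path of depth $Y+U$ is split at depth $Y$. By Pitman's
theorem and Williams' time reversal (see \cite{RY}, VI.3 and VII.4), the
reversed path has the law of $\mathbf w-2\underline{\mathbf w}$, where
$\mathbf w$ is a first passage path from $0$ to $-U$ with the same
duration. So the first half produces the face with profile $g_1^{Y,U}$.
\end{proof}

\section{The faces of the tree}\label{sec:T}

\subsection{Definition}

Let $\xi_k$ be the number of children of $v_k$, and
$S_k=\sum_{i<k}(\xi_i-1)$. We refer to \cite{LG} for the following facts.
The walk $S$ is a random walk conditioned to first hit $-1$ at time $n$.
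For $r\leq t$, the vertex $v_r$ is an ancestor of $v_t$ if and only if
$S_r=\min_{[r,t]}S$. (A vertex is its own ancestor.) The subtree of $v_r$
is finished when $S$ first reaches $S_r-1$. The value $S_t$ is the number
of children of the strict ancestors of $v_t$ which lie to the right of the
ancestral line. Finally, a forest of $k$ unconditioned trees has $m\geq1$
vertices with probability
\begin{equation}\label{eq:q}
q(k,m)=\frac km\,\P(S_m=-k),
\end{equation}
where $S$ is unconditioned in this formula. We put
$q(k,0)=\mathbf 1_{\{k=0\}}$. We add a virtual root $\partial$ at height
$-1$, with two children: $v_0$ and a virtual vertex $v_n$.

Let $M_j=n2^{-j}$. For $M_j\geq2$, the \emph{intervals of level $j$} are
the $I=[\lfloor kM_j\rfloor,\lfloor(k+1)M_j\rfloor]$, $0\leq k<2^j$. We
write $\bar I=[kM_j,(k+1)M_j]$ and $M_I=M_j$. These intervals form a binary
tree. We start with the \emph{marks} $0$ and $n$ and add the endpoints of
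these intervals one at a time, level after level. At each stage $r$, an
interval between consecutive marks is called a \emph{face}.

The \emph{skeleton} is the set of ancestors of the vertices $v_t$ with $t$
a mark. A skeleton vertex with $i$ skeleton children has $i+1$
\emph{corners}, which are the gaps before, between and after these
children. (The vertex $\partial$ has only its middle corner, and $v_n$ has
none.) The \emph{count} of a corner is the number of children in it. They
are the roots of the \emph{hanging trees}.

The corners of a face $I=[t,t']$ are those met by the exploration between
$v_t$ and $v_{t'}$. There is one at each vertex of the geodesic from $v_t$
to $v_{t'}$, except $v_{t'}$. These vertices, in this order, are the
\emph{sites} of $I$, and the lowest one is its \emph{base}. The face has
$k_I$ hanging trees, where $k_I$ is the sum of its counts. They contain
$n_I=t'-t-(H_{t'}-\text{height of the base})$ vertices. Summing over the
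hanging trees, we see that the probability of a given skeleton with given
counts is proportional to
\begin{equation}\label{eq:law}
\prod_{v}p_{\xi_v}\prod_I q(k_I,n_I),
\end{equation}
where $v$ runs over the real skeleton vertices, $\xi_v$ is the number of
children of $v$, and $I$ runs over the faces.

A skeleton vertex is \emph{special} if it is marked or has at least two
skeleton children. Otherwise it is \emph{ordinary}. An ordinary vertex has
two corners, which belong to different faces. Its factor in \eqref{eq:law}
is $p_{1+i+i'}$, where $i$ and $i'$ are its two counts. This is a
symmetric probability law on pairs, with both means equal to $\mu$, and we
call it $\varpi$. If an ordinary vertex is a site of $I$, the face which
owns its other corner is called an \emph{outer face} of $I$.

The \emph{data} $D_r$ at stage $r$ consist of the marked skeleton and of
all the counts at special vertices. They determine a profile $g_I$, with
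length $\lambda_I$, for each face $I=[t,t']$. Start at height $H_t$ and go
through the sites in order. At a special site with count $R$ in $I$, first
stay constant for a length $R/\mu$. Then, at every site, move linearly in
length $1$ to the height of the next vertex of the geodesic. We denote by
$X^r$ a process on $[0,n]$ which, given $D_r$, consists of independent
Brownian faces with profiles $g_I$ on the intervals $\bar I$.

\subsection{Neighbors}

We call $k$ a \emph{side time} of $I=[t,t']$ if
\[
k\leq t\ \text{ and }\ \min_IS\leq S_k=\min_{[k,t]}S,\qquad\text{or}\qquad
k\geq t'\ \text{ and }\ \min_IS-1\leq S_k=\min_{[t',k]}S.
\]
Let $\cn(I)$ be the set of intervals of the same level as $I$ which contain
a side time of $I$. It contains $I$. A side time of $I$ either lies in the
parent of $I$ or is a side time of this parent. Hence the parent of an
element of $\cn(I)$ belongs to $\cn(\text{parent of }I)$.

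\begin{lem}\label{lem:side}
At any stage, each outer face of a face $I$ contains a side time of $I$.
Each special site of $I$, other than its first site and its base, is the
base of a face which contains a side time of $I$.
\end{lem}

\begin{proof}
Let $v$ be a site of $I=[t,t']$ other than $v_t$ and the base. Suppose
that $v$ is an ancestor of $v_t$, and let $v_k$ be its child towards $v_t$.
As $v_k$ is not an ancestor of $v_{t'}$, $k$ is a side time. The corner
just left of $v_k$ belongs to the face $[t_1,t_2]$ with $t_1<k\leq t_2$.
There is no mark inside $I$, so $v$ has no skeleton child to the right of
$v_k$. If $v$ is special, it is therefore the base of $[t_1,t_2]$.

Suppose now that $v$ is an ancestor of $v_{t'}$, and let $k$ be the first
time after the subtree of its child towards $v_{t'}$. Then $k$ is a side
time. The corner just right of that child belongs to the face $[t_1,t_2]$
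with $t_1<k\leq t_2$, and $v$ is the base of this face if it is special.
\end{proof}

\subsection{A priori estimates}

Let $L\geq\max(4,\log n)$. We write $\osc(I)=\max_IS-\min_IS$. For
$k\in\{0,\dots,n\}$, fix nested intervals $I_j^k$ of level $j$ with
$k\in\bar I^k_j$. Let $\ca_k$ consist of the elements of the sets
$\cn(I_j^k)$, $M_j\geq L$, and of their children. It is a rooted subtree of
the dyadic tree. For a set $\ca$ of intervals, let $V(\ca)$ be the set of
real vertices which are an endpoint or the base of one of them.

\begin{lem}\label{lem:apriori}
With probability at least $1-Cn^Ce^{-L}$, the following statements hold.
\begin{itemize}
\item[(a)] All degrees are at most $CL$. For every face $I=[t,t']$ at every
stage,
\begin{gather*}
\osc(I)\leq C(\sqrt{M_IL}+L),\qquad k_I\leq C(\lambda_I+L),\\
\lambda_I+\max_{k\in I}|H_k-H_t|\leq C(\osc(I)+L).
\end{gather*}
\item[(b)] For every $k$,
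\[
|\ca_k|+\sum_{j;\,M_j\geq L}\ \max_{I\in\cn(I^k_j)}\frac{\osc(I)^2}{M_j}
+\sum_{v\in V(\ca_k)}\xi_v\leq CL.
\]
\end{itemize}
\end{lem}

\begin{proof}
The unconditioned tree has $n$ vertices with probability at least
$cn^{-3/2}$. So we may work with i.i.d.\ variables $(\xi_k,k\in\mathbb Z)$.

\emph{Proof of (a).} Bernstein's inequality bounds the degrees and the
oscillations. Consider the numbers of children to the left and to the right
of an ancestral line. The expected number of vertices of a given generation
whose line carries a given sequence of such pairs is the probability of
this sequence under $\varpi$. By Chernoff's bound, outside an event of
probability $Cn^3e^{-L}$, any $d$ consecutive strict ancestors of a vertex
of generation at most $n$ carry between $\mu d/2-CL$ and $2\mu d+CL$
children on each side. For $t<t''$, the right children along each of the
two branches of the geodesic from $v_t$ to $v_{t''}$ are at most
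$\osc([t,t''])$ in number. So this geodesic has length at most
$C(\osc([t,t''])+L)$. Also $k_I$ is at most $2\mu$ times the number of
sites plus $CL$, and $\lambda_I$ is at most the number of sites plus
$k_I/\mu$. This gives (a).

For (b) we use the following standard inequality. Let $(d_i)$ be martingale
differences for the sequence $(\xi_i)$, read forwards or backwards. Assume
$|d_i|\leq c_i(1+\xi_i)$, with $c_i$ predictable and bounded by a constant.
Then for all small $\delta>0$,
\begin{equation}\label{eq:mart}
\E\Big[\exp\Big(\delta\sum d_i-C\delta^2\sum c_i^2\Big)\Big]\leq1.
\end{equation}
It applies to the Doob martingale of a function which is $c_i$-Lipschitz in
$\xi_i$. We shall also use that the dyadic tree has at most $4^m$ rooted
subtrees with $m$ elements. Below, $\ca$ is a rooted subtree made of
intervals with $M_I\geq L/2$.

\emph{Oscillations.} Fix $\ca$, a subset $\ca'$ with at most one interval
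per level, and integers $0\leq z_I\leq C\sqrt L$ for $I\in\ca'$. The
variable $F=\sum_{\ca'}z_I\osc(I)/\sqrt{M_I}$ has mean at most
$C\sum z_I$. Its Lipschitz constants
$c_i=\sum_{I\ni i}z_I/\sqrt{M_I}$ are bounded. Indexing $\ca'$ by the
levels, we have
\[
\sum_i c_i^2\leq C\sum_{j\leq j'}z_jz_{j'}2^{-(j'-j)/2}\leq C\sum z_I^2.
\]
By \eqref{eq:mart},
$\P(F\geq\sum z_I^2)\leq\exp(C|\ca|-c\sum z_I^2)$. The event
$F\geq\sum z_I^2$ occurs when $z_I=\lfloor\osc(I)/\sqrt{M_I}\rfloor$, and
these values are admissible by (a). We sum over $(z_I)$, $\ca'$ and $\ca$.
Outside a further event of probability $Ce^{-L}$, we get for all $\ca$ and
$\ca'$
\begin{equation}\label{eq:animal1}
\sum_{I\in\ca'}\osc(I)^2/M_I\leq C(|\ca|+L).
\end{equation}

\emph{Degrees.} Fix $\ca$. The endpoints are at most $2|\ca|$ deterministic
times. The base of $I=[t,t']$ is $v_r$, where $r$ is the largest time
$r\leq t$ with $S_r\leq\min_IS$. Read the walk backwards. If $r<t$, the
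level $\min_IS$ becomes known at time $t$ and is \emph{pending} until it is
crossed at time $r$. Cut time at the left endpoints of the intervals of
$\ca$ and at the crossing times. This gives at most $2|\ca|$ pieces in
which a crossing may occur. Each of them contains at most one crossing,
namely the first passage below the highest pending level.

A centered walk with finite variance, killed when it enters $(-\infty,0]$,
visits a point $z\geq1$ at most $Cz$ times on average, whatever its
starting point (see \cite{Sp}, Section 19). So the degree at a first
passage equals $i$ with probability at most $Ci^2p_i$, uniformly in the
starting point. By the strong Markov property and the Cauchy--Schwarz
inequality, $\E[\exp(\delta\sum_{V(\ca)}\xi_v)]\leq C^{|\ca|}$ for some
$\delta>0$. Hence, outside an event of probability $Ce^{-L}$, for all $\ca$,
\begin{equation}\label{eq:animal2}
\sum_{v\in V(\ca)}\xi_v\leq C(|\ca|+L).
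\end{equation}

\emph{Size of $\ca_k$.} Fix $k$. For each $j$ with $M_j\geq L$, let
$m_j=\lceil M_j\rceil$. Let $\tau_{j,1}$ be the right endpoint of $I_j^k$,
and let $\tau_{j,i+1}$ be the first side time of $I^k_j$ which is at least
$\tau_{j,i}+m_j$. These are stopping times. Let $\nu_j$ be the number of
those which are at most $n$. The windows $[\tau_{j,i},\tau_{j,i}+m_j)$ cover
the side times to the right of $I_j^k$, and each window meets at most four
intervals of level $j$. Put
\[
\eta_{j,i}=1\wedge\frac1{\sqrt{m_j}}
\Big(S_{\tau_{j,i}}-\min_{[\tau_{j,i},\,\tau_{j,i}+m_j]}S\Big).
\]
Side times are running minima which stay above $\min_{I_j^k}S-1$. Thus
\[
\sum_{i\leq\nu_j}\eta_{j,i}\leq2+\osc(I_j^k)/\sqrt{m_j}.
\]
Given the past at time $\tau_{j,i}$, the variable $\eta_{j,i}$ has mean at
least $c$, and it is $m_j^{-1/2}$-Lipschitz in the increments of its
window. Apply \eqref{eq:mart} to minus the sum of all the corresponding
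Doob martingales. Here $c_i$ is the sum of $m_j^{-1/2}$ over the levels $j$
at which $i$ lies in a window. This sum is geometric, so
$\sum c_i^2\leq C\sum\nu_j$. With probability at least $1-e^{-L}$ we get
\[
c\sum_j\nu_j\leq\sum_j\big(2+\osc(I_j^k)/\sqrt{m_j}\big)
+C\delta\sum_j\nu_j+L/\delta.
\]
Take $\delta$ small and apply \eqref{eq:animal1} to the chain $(I^k_j)_j$.
This gives $\sum\nu_j\leq CL$. The side times on the left are handled in
the same way with the reversed walk. So $|\ca_k|\leq CL$ for all $k$, and
(b) follows from \eqref{eq:animal1} and \eqref{eq:animal2} with
$\ca=\ca_k$.
\end{proof}

\section{Two coupling lemmas}\label{sec:Q}

We begin with an elementary bound. Let $K>0$, $r\geq1$, and let $Z\geq0$
satisfy $\P(Z>z)\leq Ce^{-cz^2/N}$. Assume $Z\leq\varepsilon_0N$ and
$0\leq A\leq2\varepsilon_0$. If $\varepsilon_0$ is small enough in terms of
$K$, $c$ and $C$, then
\begin{equation}\label{eq:star}
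\E\Big[\exp\Big(K\frac{rZ}N+K\Big(A+\frac ZN\Big)\frac{Z^2}N\Big)\Big]
\leq\exp\Big(C_K\Big(\frac r{\sqrt N}+\frac{r^2}N+A\Big)\Big).
\end{equation}
Indeed, we have $\E[e^{tZ/\sqrt N}]\leq e^{C(t+t^2)}$ for $t\geq0$. As
$2K(A+Z/N)\leq c/2$, the exponential of twice the second term has mean
$1+O(A+N^{-1/2})$. The Cauchy--Schwarz inequality gives \eqref{eq:star}.

The first lemma is a quantile inequality in the style of \cite{KMT}.

\begin{lem}\label{lem:quantile}
Given $c_0,K>0$, there are $\varepsilon_0,C>0$ with the following property.
Let $\beta\geq1$ and $N^{-1/2}\leq a\leq\varepsilon_0$. Let $\varphi$ be a
probability density on an interval of length at most $\varepsilon_0N$, with
median $x_0$. Assume that $\varphi(x)e^{c_0x^2/N}$ is log-concave and that
$\varphi(x_0)\geq c_0a$. Set
\[
r(x)=\beta+\frac{(x-x_0)^2}N,\qquad A(x)=a+\frac{|x-x_0|}N,\qquad
E(x)=r(x)A(x)+\frac{r(x)^2}N.
\]
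Let $Z$ have density proportional to $\varphi e^{\eta}$, with
$|\eta|\leq KE$. Then its quantile transform $Z'$ with density $\varphi$
satisfies $|Z-Z'|\leq Cr(Z)$.
\end{lem}

\begin{proof}
Let $\Phi$ and $F$ be the distribution functions of $Z'$ and $Z$. For
$x\geq x_0$, the hazard rate $\varphi/(1-\Phi)$ is at least
$2\varphi(x_0)$, and at least $-(\log\varphi)'(x)$. The mode is within
$C\sqrt N$ of $x_0$, so the hazard rate is at least $cA(x)$. Given $Z'>x$,
the overshoot $Z'-x$ therefore has a tail bounded by $e^{-cz^2/N}$. We also
have
\[
E(x+z)\leq C\Big(E(x)+\frac{r(x)z}N+\Big(A(x)+\frac zN\Big)\frac{z^2}N\Big).
\]
By \eqref{eq:star} and Jensen's inequality,
$\E[e^{\eta(Z')}\mid Z'>x]=e^{O(E(x))}$. The same holds on the left of
$x_0$. Since $E$ increases with $|x-x_0|$, we deduce that for all $x$
\[
\log\frac{F(x)}{1-F(x)}=\Lambda(x)+O(E(x)),\qquad\text{where }
\Lambda=\log\frac\Phi{1-\Phi}.
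\]
Thus $|\Lambda(Z')-\Lambda(Z)|\leq CE(Z)$. On the other hand
$\Lambda'\geq cA$, so the left-hand side is at least
$c(|Z-Z'|A(Z)+|Z-Z'|^2/N)$. The result follows.
\end{proof}

The second lemma corrects the polynomial factor in \eqref{eq:h}.

\begin{lem}\label{lem:round}
Let $y\in[0,\lambda]$, $\pi(v)=(y+v)(\lambda-y+v)$ and $\delta\geq1$. Let
$P(0),\dots,P(u_*)$ be non-negative numbers such that
$P(0)\leq\delta\pi(\delta)$, $P(u)\leq\pi(u+\delta)$ for $u\geq1$, and
$P(u)\geq\pi(u-\delta)$ for $u\geq\delta$. Starting from $0$, cut $\R_+$
into consecutive intervals on which $\pi$ has integrals $P(0),P(1),\dots$
Then the interval of index $u$ lies within $3\delta$ of $u$.
\end{lem}

\begin{proof}
Since $\pi$ increases, $P(0)+\dots+P(u)$ lies between
$\int_0^{(u-\delta)_+}\pi$ and $\int_0^{u+3\delta}\pi$.
\end{proof}

\section{Splitting a face}\label{sec:S}

We consider the step from stage $r$ to stage $r+1$, in which a face $I$ of
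level $j$ receives a new mark $t''$ and is split into $I_1$ and $I_2$. We
write $N=M_j/2$, $g=g_I$ and $\lambda=\lambda_I$. Let $\ck$ be the
$\sigma$-field generated by $D_r$ and by the counts at the ordinary
vertices which are not sites of $I$.

We group the ordinary sites of $I$ into \emph{blocks} $\alpha$, according
to their outer face $I_\alpha$. Let $d_\alpha$ be the size of the block,
$K_\alpha$ the sum of the counts of $I_\alpha$ outside the block, and
$\ell_\alpha=d_\alpha+K_\alpha/\mu$. Let $J\geq1$ be the number of blocks
plus the number of special sites. The variable
\begin{equation}\label{eq:beta}
\beta=J+\frac1N\Big(\lambda^2+\max_\alpha(\lambda_{I_\alpha}+\ell_\alpha)^2\Big)
\end{equation}
is $\ck$-measurable.

We locate $v_{t''}$ as follows. The \emph{slots} of $I$ are its ordinary
sites and the roots of its hanging trees at special sites. The
\emph{position} of a site is the abscissa at which its part of $g$ starts.
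The position of the $(i+1)$-th root at a special site is that of the site
plus $i/\mu$. If $v_{t''}$ lies in a hanging tree, let $s$ be the position
of the corresponding slot, and $u\geq1$ the distance from $v_{t''}$ to the
site. Otherwise $v_{t''}$ is a site which comes after the base. We then let
$s$ be its position and $u=0$.

\begin{prop}\label{prop:step}
There is $\varepsilon>0$ for which the following holds. Using additional
randomness, one can construct a pair $(Y',U')$ whose conditional density
given $\ck$ is proportional to $h$, and such that
\[
\P\Big(\beta\leq\varepsilon^4N,\ u\leq\varepsilon N,\
|s-Y'|+|u-U'|>C\big(\beta+u^2/N\big)\Big)\leq Ce^{-cN}.
\]
\end{prop}

In the rest of this section we condition on $\ck$ and assume
$\beta\leq\varepsilon^4N$ and $u\leq\varepsilon N$. The constants implied
by $O(\cdot)$ do not depend on $\varepsilon$, which is chosen small at the
end.

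\subsection{The law of the new vertex}

The numbers $\mu^{-1}p_{2+i+i'+o}$ define a probability law $\varpi'$ on
triples $(i,i',o)$. Let $\mu'$ be the mean of $o$ under this law. We give
the \emph{weight} $w=1/\mu$ to each slot at a special site, and the weight
\[
w=\frac{K_\alpha+\mu(d_\alpha-1)+\mu'}{K_\alpha+\mu d_\alpha}
\]
to each site of the block $\alpha$. The sum of $|w-1|$ over a block is
$O(1)$. So the total weight of the slots before position $s$ is
$s+O(J)$, and the weight $\bar w$ of all the slots is $\lambda+O(J)$. Each
$w$ is either $0$ or at least $c$. It vanishes only when a hanging tree of
$I$ at that site would force $k_{I_\alpha}=0$, which is impossible because
$n_{I_\alpha}>0$. As $I$ has a hanging tree, we get $\bar w\geq c$. We set
\begin{gather*}
\ell_1=s+u,\qquad \ell_2=\lambda-s+u,\qquad z=|s-\lambda/2|+u,\\
B=\beta+\frac{u^2}N,\qquad \ce=\frac{B(z+\sqrt N)}N+\frac{B^2}N.
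\end{gather*}
We write $\cst$ for $\ck$-measurable quantities which depend neither on the
slot nor on $u$.

\begin{lem}\label{lem:law}
For $u\geq1$, the conditional probability of a given slot and of $u$ is
\[
\cst\cdot w\,P\,G(s,u)\,e^{O(\ce)},
\]
where
$(\ell_1-C\beta)_+(\ell_2-C\beta)_+\leq P\leq(\ell_1+C\beta)(\ell_2+C\beta)$.
For $u=0$ and a given site, the same formula holds with the same $\cst$,
with $w=1$, and with $0\leq P\leq C(\ell_1+C\beta)(\ell_2+C\beta)$.
\end{lem}

\begin{proof}
\emph{Step 1: tilting.} Let $\psi(\gamma)=\log\E[e^{-\gamma(\xi-1)}]$, so
that $\psi(\gamma)=\mu\gamma^2+O(\gamma^3)$. Let $\P_\gamma$ be the law of
the walk with steps tilted by $e^{-\gamma(\xi-1)}$, and put
$\Gamma_\gamma(k,m)=\sqrt{2\pi m\psi''(\gamma)}\,\P_\gamma(S_m=-k)$. By
\eqref{eq:q},
\begin{equation}\label{eq:tilt}
q(k,m)=\frac{k\,e^{m\psi(\gamma)-\gamma k}}{\sqrt{2\pi m^3\psi''(\gamma)}}\,
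\Gamma_\gamma(k,m).
\end{equation}
The local limit theorem with remainder (\cite{P}, Chapter VII) states that
\[
\Gamma_\gamma(k,m)=\exp\Big(-\frac{(k-m\psi'(\gamma))^2}{2m\psi''(\gamma)}\Big)
+O(m^{-1/2}),
\]
uniformly in $k$. It is uniform for $\gamma$ near $0$, since these laws
have uniformly bounded moments and are uniformly aperiodic. If $k/m$ is
small, choose $\gamma'$ with $m\psi'(\gamma')=k$. Comparing
\eqref{eq:tilt} at $\gamma$ and at $\gamma'$ gives the second of the bounds
\begin{equation}\label{eq:Gamma}
\Gamma_\gamma(k,m)\leq e^{C/\sq                                                rt m},\qquad
\Gamma_\gamma(k,m)\geq\exp\Big(-\frac{C(k-m\psi'(\gamma))^2}m-\frac C{\sqrt m}\Big).
\end{equation}
The first one holds for all $k$, the second one for $k/m$ small and $m$
large.

\emph{Step 2: an exact formula.} Write $k_i,n_i$ for $k_{I_i},n_{I_i}$,
$i=1,2$, and $k_\alpha,n_\alpha$ for $k_{I_\alpha},n_{I_\alpha}$. By
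\eqref{eq:law} at stage $r+1$, the probability we want is
\begin{equation}\label{eq:exact}
\cst\cdot\omega\;
\E\Big[q(k_1,n_1)\,q(k_2,n_2)\prod_\alpha q(k_\alpha,n_\alpha)\Big].
\end{equation}
Here $\omega=\mu$ if $u\geq1$ and the slot is an ordinary site, and
$\omega=1$ otherwise. Under $\E$ the unknown counts at different vertices
are independent, with the following laws.
\begin{itemize}
\item An ordinary site carries a pair with law $\varpi$. One count goes to
$k_1$ or $k_2$, and the other to $k_\alpha$.
\item If $u\geq1$ and the slot is an ordinary site, this site carries
instead a triple with law $\varpi'$, which goes to $(k_1,k_2,k_\alpha)$.
\item If $u\geq1$, the $u-1$ new ordinary vertices carry pairs with law
$\varpi$, which go to $(k_1,k_2)$. The vertex $v_{t''}$ carries a count with
law $p$, which goes to $k_2$.
\end{itemize}
Subtract $\mu$ from the counts with law $\varpi$. By the definition of the
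profile, $k_i-\mu\ell_i$ is the sum of its centered counts, of at most two
further counts, and of a non-random term $e_i=O(J)$ which comes from the
unit segments at the special sites. Moreover $e_1+e_2=\cst+O(1)$. We also
have $n_i=N+O(\lambda+u+1)$, $n_1+n_2=\cst-u$ and $n_\alpha\in[N/2,3N]$.

We apply \eqref{eq:tilt} with $\gamma_i=\ell_i/(2N)$ for $i=1,2$, and with
$\gamma_\alpha$ defined by $n_\alpha\psi'(\gamma_\alpha)=\mu\ell_\alpha$.
Put $\gamma_0=\lambda/(4N)$, and let $\gamma_*$ be the largest of all these
parameters. Then
\begin{equation}\label{eq:sizes}
|\gamma_i-\gamma_0|\leq\frac z{2N},\qquad
\gamma_*=O(\sqrt{B/N}),\qquad \lambda+u+1=O(\sqrt{BN}).
\end{equation}

\emph{Step 3: the exponential factors.} We use \eqref{eq:sizes} throughout.
The square roots in \eqref{eq:tilt} contribute $\cst\cdot e^{O(B/\sqrt N)}$.
The derivative of $\psi(\gamma)-\mu\gamma^2$ is $O(\gamma^2)$, so
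\[
N\psi(\gamma_i)-\mu\gamma_i\ell_i=-\frac{\ell_i^2}{2\kappa N}+\cst+O(Bz/N).
\]
Replacing $\gamma_1$ and $\gamma_2$ by $\gamma_0$, we get
\begin{align*}
\sum_{i=1,2}(n_i-N)\psi(\gamma_i)
&=\cst-u\psi(\gamma_0)+O(Bz/N)=\cst+O(Bz/N),\\
\gamma_1e_1+\gamma_2e_2&=\cst+O(\gamma_0+Jz/N).
\end{align*}
Let $\chi$ be the log-Laplace transform of the centered law $\varpi$. It
vanishes at $0$ together with its gradient. An ordinary site contributes
$\chi(\gamma_i,\gamma_\alpha)=\chi(\gamma_0,\gamma_\alpha)+O(\gamma_*z/N)$,
and there are at most $\lambda$ of them. The new ordinary vertices
contribute $O(u\gamma_*^2)$ in all. The triple and $v_{t''}$ contribute
$O(\gamma_*)$. All these errors are $O(\ce)$. Hence \eqref{eq:exact} equals
\begin{equation}\label{eq:tilted}
\cst\cdot\omega\,G(s,u)\,e^{O(\ce)}\;
\hat\E\Big[k_1k_2\prod_\alpha k_\alpha\cdot\Gamma\Big].
\end{equation}
Here $\hat\E$ is the tilted product measure, and $\Gamma$ is the product of
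the at most $J+2$ factors $\Gamma_\gamma$.

\emph{Step 4: the factor $\Gamma$.} Let $Q^*$ be $\hat\E$ biased by
$k_1k_2\prod k_\alpha$. (If this product vanishes a.s., so does
\eqref{eq:tilted}, and this step is not needed.) Expand the product into
monomials. We see that $Q^*$ is a mixture of product measures. In each of
them, all counts have uniformly bounded second moments and have mean
$\mu+O(\gamma_*)$, except that the mean is only $O(1)$ at $O(J)$ vertices.
Each block contains $O(1)$ of these vertices.

Let $\Delta_i=k_i-n_i\psi'(\gamma_i)$ and
$\Delta_\alpha=k_\alpha-\mu\ell_\alpha$. We have
$n_i\psi'(\gamma_i)=\mu\ell_i+O(B)$. In each product measure, $\Delta_i$
thus has mean $O(B)$ and variance $O(\ell_i+1)$, while $\Delta_\alpha$ has
mean $O(1+d_\alpha\gamma_*)$ and variance $O(d_\alpha)$. Therefore
\[
Q^*\Big[\Delta_1^2+\Delta_2^2+\sum_\alpha\Delta_\alpha^2\Big]
=O(\lambda+u+B^2)=O(N\ce).
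\]
Let $\Omega$ be the event that all these variables are at most
$\varepsilon N$ in absolute value. By Chebyshev's inequality,
$Q^*(\Omega^c)\leq\min(1/2,C\ce)$. We use the first bound of
\eqref{eq:Gamma} everywhere, and the second one on $\Omega$ together with
Jensen's inequality. This gives $Q^*[\Gamma]=e^{O(\ce)}$.

\emph{Step 5: the polynomial.} The blocks are independent under $\hat\E$.
Replacing $\gamma_1$ and $\gamma_2$ by $\gamma_0$ changes each
$\hat\E[k_\alpha]$ by a factor $e^{O(z/N)}$. If the block $\alpha$ contains
the triple, this multiplies $\hat\E[k_\alpha]$ by $we^{O(\gamma_*)}$. So for
$u\geq1$,
\[
\omega\prod_\alpha\hat\E[k_\alpha]=\cst\cdot\mu w\,e^{O(\ce)}.
\]
For $u=0$ the same holds with $1$ in place of $\mu w$. It remains to
estimate the mean of $k_1k_2$ under $\hat\E$ biased by $\prod k_\alpha$.
This is again a mixture of product measures as above. In each of them,
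$k_i$ has mean $\mu e^{O(\gamma_*)}(\ell_i+O(J))$, and the covariance of
$k_1$ and $k_2$ is $O(u)$. Since $u\leq\min(\ell_1,\ell_2)$, the mean of
$k_1k_2$ is $\mu^2e^{O(\gamma_*)}P$, with $P$ as in the statement.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

On the event where $\beta>\varepsilon^4N$ or $u>\varepsilon N$, we draw
$(Y',U')$ independently, with density proportional to $h$. From now on we
condition on the complement.

\emph{Smoothing the position.} Cut $[0,\lambda]$ into consecutive intervals
of lengths $w\lambda/\bar w$, one for each slot. If $u\geq1$, let $Y$ be
uniform on the interval of the slot. If $u=0$, let $Y$ be uniform on
$[s-1,s]$. These last intervals have disjoint interiors. In all cases
$|Y-s|=O(\beta)$, and thus $G(Y,u)=G(s,u)e^{O(\ce)}$. From now on we use
$Y$ in place of $s$ in $\ell_1$, $\ell_2$, $z$ and $\ce$, which changes
$\ce$ by a bounded factor. By Lemma \ref{lem:law}, the density of $(Y,u)$
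is
\begin{equation}\label{eq:dens}
\cst\cdot P(Y,u)\,G(Y,u)\,e^{O(\ce)}.
\end{equation}
Here $P$ satisfies the bounds of that lemma, except that the bound for
$u=0$ is multiplied by $\lambda/\bar w$. This ratio is $O(\beta)$, and it
is at most $2$ if $\lambda\geq C_1\beta$ with $C_1$ large.

\emph{The law of $Y$.} We apply Lemma \ref{lem:round} with $y=Y$, in one of
two ways. Suppose that $\lambda\geq\max(\sqrt N,C_1\beta)$ and
$|Y-\lambda/2|\leq\lambda/4$. Then $P=\ell_1\ell_2e^{O(\beta/\sqrt N)}$ for
$u\geq1$. We move this exponential into $e^{O(\ce)}$ and take
$\delta=O(1)$. Otherwise $\lambda=O(\sqrt N+\beta+|Y-\lambda/2|)$, and we
take $\delta=O(\beta)$. In both cases
$\delta(\lambda+u+\delta)/N=O(\ce)$, so moving $u$ by $3\delta$ changes $G$
by a factor $e^{O(\ce)}$. Summing \eqref{eq:dens} over $u$, we find that
the density of $Y$ is
\[
\cst\cdot\int_0^{U_*}h(Y,v)\,e^{O(\ce)}\,dv,\qquad\text{for some }
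U_*\in[\varepsilon N/2,\,2\varepsilon N],
\]
where $\ce$ is evaluated at $(Y,v)$.

Put $a=(\lambda+\sqrt N)/N$. As a function of $v$, $h(y,v)$ is a quadratic
polynomial with non-negative coefficients times
$e^{-(v^2+\lambda v)/(\kappa N)}$. The associated probability law
$\varphi_y$ therefore has a tail bounded by $Ce^{-cv^2/N}$, and its mean is
$O(1/a)$. We have
\[
\ce=O\Big(\ce_Y+\frac{\beta v}N+\Big(a+\frac vN\Big)\frac{v^2}N\Big),
\qquad\text{where }\ce_Y=\frac{\beta(|Y-\lambda/2|+\sqrt N)+\beta^2}N.
\]
Also $a=O(\beta/\sqrt N)$ and $\varphi_Y([U_*,\infty))=O(N^{-1/2})$. By
\eqref{eq:star} and Jensen's inequality, the density of $Y$ is
$\cst\cdot m(Y)e^{O(\ce_Y)}$, where $m(y)=\int_0^\infty h(y,v)\,dv$.

The function $m$ is symmetric about $\lambda/2$. It is a positive concave
function times $e^{-(y-\lambda/2)^2/(\kappa N)}$. So Lemma
\ref{lem:quantile} applies, with its parameter $a$ equal to $N^{-1/2}$. It
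gives $Y'$ with density proportional to $m$, and
$|Y-Y'|=O(\beta+\lambda^2/N)=O(\beta)$.

\emph{The law of $u$ given $Y$.} We apply Lemma \ref{lem:round} again, now
with $y=Y'$ and $\delta=O(\beta)$. Let $U$ be drawn in the interval of
index $u$ with density proportional to $\pi$. Then $|U-u|=O(\beta)$. The
function $G$ is a product of a function of $y$ and a function of $u$. So,
given $Y$, the variable $U$ lies in an interval $[0,U_*]$ as above, with
density proportional to $\varphi_{Y'}(U)e^{\eta(U)}$, where
\[
\eta(U)=O\Big(\ce+\frac{\beta(\lambda+U+\beta)}N\Big)
=O\Big(\Big(\beta+\frac{U^2}N\Big)\Big(a+\frac UN\Big)
+\frac1N\Big(\beta+\frac{U^2}N\Big)^2\Big).
\]
The normalized restriction of $\varphi_{Y'}$ to $[0,U_*]$ is log-concave
with mean $O(1/a)$. So its median is $O(\sqrt N)$ and its value there is at
least $ca$. Lemma \ref{lem:quantile} gives $U''$ with this restricted law,
and $|U-U''|=O(\beta+U^2/N)$. Finally we couple $U''$ with a variable $U'$
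of law $\varphi_{Y'}$, so that they are equal except with probability
$Ce^{-c\varepsilon^2N}$. The pair $(Y',U')$ has density proportional to
$h$. \qed

\section{The main result}\label{sec:M}

\begin{theo}\label{th:main}
Assume \eqref{eq:hyp}. There are $c,C>0$ with the following property. For
every $n$ such that $T_n$ is defined, there is a coupling of $T_n$ and
$\mathbf e$ for which \eqref{eq:main} holds for all $x\geq0$. Conversely,
for any sequence of couplings, the maximum in \eqref{eq:main} is at least
$(\log n)/(2\sigma^2)-1$ with probability tending to $1$.
\end{theo}

\begin{proof}
\emph{One step.} We use the notation of Section \ref{sec:S}. By Lemma
\ref{lem:split}, we may build $X^r$ on $\bar I$ from the profiles
$g_1^{Y',U'}$, $g_2^{Y',U'}$ and two independent bridges. We build
$X^{r+1}$ from the same two bridges. On the other faces we also use the
same bridges for both processes.

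At most two vertices become special in this step: $v_{t''}$, and the site
from which it hangs. Let $\Xi_r$ be the sum of the degrees of those which
do. The profiles of $I_1$ and $I_2$ are obtained from $g_1^{s,u}$ and
$g_2^{s,u}$ by inserting or removing flat pieces of total length
$O(1+\Xi_r)$. Any other profile is unchanged, unless one of its sites
becomes special, in which case it gains a flat piece of length
$O(\xi_v)$, where $v$ is this site.

Let $L\geq\max(4,\log n)$, and let $\mathcal G$ be the event of Lemma
\ref{lem:apriori}. Put
\[
\bar\beta_r=J+\frac1N\Big(\lambda^2+\max_\alpha\lambda_{I_\alpha}^2+u^2+L^2\Big).
\]
This is a function of $D_{r+1}$. Assume $M_j\geq L$. All faces have level
$j$ or $j+1$, so Lemma \ref{lem:side} gives $J\leq4|\cn(I)|+2$. By Lemma
\ref{lem:apriori}, we have on $\mathcal G$
\begin{equation}\label{eq:betabar}
\beta+\frac{u^2}N\leq C\bar\beta_r,\qquad
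\bar\beta_r\leq C\Big(|\cn(I)|+\max_{I'\in\cn(I)}\frac{\osc(I')^2}{M_j}
+\frac{L^2}{M_j}\Big)\leq CL.
\end{equation}
Choose $C_*\geq1$ large, and assume $N\geq C_*L$. Then $\mathcal G$ implies
$\beta\leq\varepsilon^4N$ and $u\leq\varepsilon N$. By Proposition
\ref{prop:step} and \eqref{eq:lip}, with probability at least
$1-Cn^Ce^{-L}$,
\begin{equation}\label{eq:onestep}
\sup_{\bar I}|X^r-X^{r+1}|\leq C(\bar\beta_r+\Xi_r).
\end{equation}
On any other face the difference is $0$, or at most $C\xi_v$ if a site $v$
of that face becomes special.

\emph{Gluing.} Draw $T_n$, and draw the process of the last stage given its
data. Then, for decreasing $r$, draw $X^r$ from its conditional law given
$(D_{r+1},X^{r+1})$ in the coupling above. By induction, each triple
$(D_{r+1},X^{r+1},X^r)$ has the law just described. The event
\eqref{eq:onestep} depends only on this triple, and the construction does
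not depend on $L$. So, with probability at least $1-Cn^Ce^{-L}$, the event
$\mathcal G$ holds and \eqref{eq:onestep} holds at all the steps with
$N\geq C_*L$.

\emph{Summing the errors.} Let $j_*$ be the first level with
$M_{j_*}<2C_*L$, and $r_*$ the stage at which the faces are the intervals
of level $j_*$. Fix $k$, and consider the steps before $r_*$. For each
$j<j_*$, one of them splits $I_j^k$. By \eqref{eq:betabar} and Lemma
\ref{lem:apriori}(b), the corresponding terms $\bar\beta_r$ add up to at
most $CL$. Here we use that $\sum_{j<j_*}L^2/M_j\leq L$.

Every other contribution at time $k$ is the degree of a vertex which
becomes special, and a vertex does so only once. If the step splits
$I_j^k$, this vertex is an endpoint or the base of a child of $I^k_j$.
Otherwise it is a special site of the face $I_j^k$ or $I^k_{j+1}$. In both
cases it belongs to $V(\ca_k)$, by Lemma \ref{lem:side} and the remark
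before it. Lemma \ref{lem:apriori}(b) now gives
$|X^0_k-X^{r_*}_k|\leq CL$.

At stage $r_*$, the faces have durations $O(L)$ and, by Lemma
\ref{lem:apriori}(a), their profiles have lengths $O(L)$. With probability
at least $1-Cne^{-L}$, all their bridges are bounded by $CL$. Then, on each
face $[t,t']$, both $X^{r_*}$ and $H$ stay within $CL$ of $H_t$. Finally,
the only face of stage $0$ has a profile of length $2+\xi_0/\mu\leq CL$
which starts at $0$. By \eqref{eq:lip}, $X^0$ is within $CL$ of the
excursion built from the same bridge, which has the law of
$(2\sqrt n/\sigma)\,\mathbf e(\cdot/n)$.

We have shown that the maximum in \eqref{eq:main} is at most $C_2L$ with
probability at least $1-Cn^{C_3}e^{-L}$. Taking
$L=4+(C_3+1)\log n+x/C_2$ gives \eqref{eq:main}.

\emph{Lower bound.} Let $m=\lceil\kappa\log n/4\rceil$. We always have
$H_{k+m}-H_k\leq m$. A Brownian motion with variance $\kappa$ has about
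$n/(2m)$ independent increments of duration $m$ in $[n/4,3n/4]$. With
probability tending to $1$, one of them exceeds
$\sqrt{\kappa m\log n}\geq\kappa\log n/2$. The same holds for the
excursion, since the law of the increments of $\mathbf e$ on $[1/4,3/4]$ is
absolutely continuous with respect to the Wiener measure. So twice the
maximum is at least $\kappa\log n/4-1$.
\end{proof}

\begin{rem}\label{rem:GHP}
Outside an event of probability $Cn^Ce^{-L}$, the rescaled excursion
oscillates by at most $CL$ on each unit interval. So \eqref{eq:main} also
holds for the supremum over real times, with $H$ interpolated linearly.
Hence the means of a $1$-Lipschitz functional of
$\sigma H_{nt}/(2\sqrt n)$ and of $\mathbf e$ differ by
$O(\log n/\sqrt n)$. The distance between $v_k$ and $v_l$ is within $2$ of
$H_k+H_l-2\min_{[k,l]}H$. So the same rate holds for the expected
Gromov--Hausdorff--Prokhorov distance between the rescaled tree and the
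Brownian tree coded by $\mathbf e$.
\end{rem}

\section{The super-critical height process}\label{sec:super}

Let $\theta\in\R$ and $a>0$. In this section the constants may depend on
$\theta$ and $a$, and Brownian motions are standard. The height process of
\cite{D} for the mechanism $2u^2+4\theta u$, cut at level $a$, is the
Brownian motion $H^{\theta,a}$ with drift $-2\theta$ reflected in $[0,a]$.
Let $\mathbf H$ be an excursion of $H^{\theta,a}$ away from $0$,
conditioned to reach $a$.

Consider the offspring law proportional to $p_ke^{-4\theta k/(\sigma^2n)}$.
Its mean is $1-4\theta/n+O(n^{-2})$, so it is super-critical for
$\theta<0$. Condition the Galton--Watson tree to reach generation
$\lfloor an\rfloor$, and remove the later generations. Let $\mathbf H^n$ be
its interpolated height process, with heights divided by $n$ and times
divided by $\sigma^2n^2/4$. For continuous functions $f_i$ on
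$[0,\zeta_i]$, $i=1,2$, we use the Skorohod-type distance
\[
d(f_1,f_2)=\inf\big(\|\tau_1-\tau_2\|_\infty
+\|f_1\circ\tau_1-f_2\circ\tau_2\|_\infty\big),
\]
where $\tau_i$ runs over the continuous non-decreasing maps from $[0,1]$
onto $[0,\zeta_i]$.

\begin{theo}\label{th:super}
Assume \eqref{eq:hyp}. For $n$ large, there is a coupling such that
\[
\P\Big(d(\mathbf H^n,\mathbf H)>\frac{C(\log n)^2}n\Big)
\leq\frac{C(\log n)^2}n.
\]
\end{theo}

\begin{proof}
As in \cite{D,AD,HL} we change measure from the critical case. We switch
the drift off smoothly above level $a$, so that the density becomes a
Lipschitz function of the heights.

\emph{The two densities.} Let $b$ be a smooth function equal to $-2\theta$
on $[0,a+1]$ and to $0$ on $[a+2,\infty)$. Put $\mathsf V=(b'+b^2)/2$ and
$\gamma_i=2b(i/n)/(\sigma^2n)$. Let $f$ be the generating function of $p$.
Let $\nu_n$ be the law of the tree in which generation $i$ has offspring
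law $p_ke^{\gamma_{i+1}k}/f(e^{\gamma_{i+1}})$. Its first
$\lfloor an\rfloor$ generations have the required law, and it is a.s.\
finite. Write $|v|$ for the generation of $v$, and $Z$ for the number of
vertices with $|v|\leq(a+3)n$. The density of $\nu_n$ with respect to the
critical law is
\[
F=e^{-\gamma_0}\prod_v\frac{e^{\gamma_{|v|}}}{f(e^{\gamma_{|v|+1}})}
=\exp\Big(-\frac4{\sigma^2n^2}\sum_v\mathsf V(|v|/n)
+O\Big(\frac1n+\frac Z{n^3}\Big)\Big).
\]
Let $\mathbf n$ be It\^o's measure of positive excursions $e$, and
$F'=\exp(-\int\mathsf V(e_t)\,dt)$. By Girsanov's theorem and It\^o's
formula, $\nu=F'\mathbf n$ is the excursion measure of the diffusion with
drift $b$ reflected at $0$. Erasing the time spent above $a$ turns this
diffusion into $H^{\theta,a}$, by the proof of Lemma 2.1 in \cite{D}.

\emph{Tails.} We restrict $n\nu_n$ and $\nu$ to rescaled heights at least
$a/2$. We claim that, outside a mass $O(1/n)$, we have
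$Z\leq Cn^2\log n$ and the size lies in $[cn^2/\log n,\,n^{10}]$. Let
$u_i$ be the logarithm of the mean of $\exp(\epsilon Z_i/n^2)$, where $Z_i$
is the contribution to $Z$ of a subtree rooted at generation $i$. As long
as $u_{i+1}$ is small,
\[
u_i\leq\epsilon/n^2+(1+C/n)u_{i+1}+Cu_{i+1}^2.
\]
So $u_0\leq C/n$ for $\epsilon$ small, which bounds $Z$. Beyond generation
$(a+2)n$ the tree is critical, that generation has bounded mean, and a
critical tree has more than $m$ vertices with probability $O(m^{-1/2})$.
This gives the upper bound on the size. The lower bound follows from
Theorem \ref{th:main} and the Gaussian tail of $\max\mathbf e$, since
$F\leq C$ for sizes below $n^2$.

Under $\nu$, the same bounds hold for the duration and for the time spent
below $a+3$, after rescaling. Moreover, for given $\delta\in(0,a/6)$, the
time spent in $[a-3\delta,a+3\delta]$ is at most $C\delta\log n$ outside a
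mass $O(1/n)$. Both occupation bounds follow from Kac's moment formula,
since the Green function of the diffusion killed at $0$ is bounded on
$\R_+\times[0,a+3]$.

\emph{The coupling.} For $m$ in the above range, the critical tree has size
$m$ with probability
$(\sigma\sqrt{2\pi})^{-1}m^{-3/2}(1+O(\sqrt{\log n}/n))$. We normalize
$\mathbf n$ so that, up to the same relative error, $n$ times this
probability is the mass of the durations in
$\frac4{\sigma^2n^2}[m,m+1)$. Given $m$, we couple the tree and the
excursion by Theorem \ref{th:main}, Remark \ref{rem:GHP} and Brownian
scaling. For any fixed $K$, with probability at least $1-n^{-K}$, the
rescaled height process is within $\delta=C_K\log n/n$ of $e$, and its
steps are at most $\delta$.

If the tree or the excursion satisfies the tail bounds, its density is at
most $n^C$. So the exceptional event has mass $O(1/n)$ for $K$ large.
Outside this event, $F/F'=1+O((\log n)^2/n)$, because $\mathsf V$ is
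Lipschitz and vanishes above $a+2$. We weight the coupling by
$\min(F,F')$. This matches $n\nu_n$ and $\nu$ on the heights at least
$3a/4$, up to a mass $O((\log n)^2/n)$. On matched pairs, the events of
reaching $\lfloor an\rfloor$ and of reaching $a$ can differ only if
$|\max e-a|\leq2\delta$, which has mass $O(\delta)$. As
$0<\nu(\max e\geq a)<\infty$, we may condition on these events.

Finally, we parametrize the two cut functions by the time before cutting.
Both are then within $O(\delta)$ of $e\wedge a$. Their clocks differ by at
most $O(n^{-2})$ plus the time spent by $e$ in $[a-3\delta,a+3\delta]$,
which is $O(\delta\log n)$.
\end{proof}

\begin{rem}
We do not claim that the power of $\log n$ in Theorem \ref{th:super} is
optimal. Periodic offspring distributions are not covered here.
Aperiodicity is used through the local limit theorem.
\end{rem}

\end{document}
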